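\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Cand}{C_{\wedge}}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\DeclareMathOperator{\supp}{supp}

\title{Tight Bounds for Monotone Circuits: from 3SUM to $k$-SUM}
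\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponent of $k$-SUM for monotone circuits. The input consists of subsets of $k$ fixed sets of at most $n$ integers, given as characteristic vectors. The circuit must decide whether one can pick a number from each subset so that the sum is zero. Meet-in-the-middle does this with $O(n^{\lceil k/2\rceil})$ gates. For every fixed $k\ge 3$ we give explicit sets for which
\[
  n^{\lceil k/2\rceil}\cdot 2^{-O(\sqrt{\log n})}
\]
AND gates are necessary, even if OR gates are free.

In particular, 3SUM on an interval of length $n$ needs $n^{2-o(1)}$ gates. The best bound we know of in earlier work, for any explicit monotone 3-DNF on $n$ variables, is about $n^{3/2}$. Nearly quadratic bounds also follow for detecting three-term progressions and collinear triples. The proof uses Razborov's method of approximations with a new distribution of negative inputs, obtained from many linear hash functions by an almost unanimous vote.
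\end{abstract}

\section{Introduction}

The $k$-SUM problem asks whether $k$ given sets of $n$ integers contain $k$ numbers, one from each set, that add up to zero. The textbook algorithm lists the partial sums of the two halves and looks for a match, in about $n^{\lceil k/2\rceil}$ steps. Since Gajentaan and Overmars~\cite{GO95} reduced 3SUM to a long list of geometric problems, this running time has been a standard point of reference in the study of polynomial time.

Unconditional lower bounds are available only in restricted models. Erickson~\cite{Erickson99} proved an $\Omega(n^{\lceil k/2\rceil})$ bound for decision trees whose queries are linear in $k$ of the numbers; see also~\cite{AC05}. Slightly wider queries already defeat this bound~\cite{GP18,KLM19}.

We consider monotone circuits. Fix finite \emph{universes} $U_1,\dots,U_k\subseteq\Z$. The input consists of subsets $X_a\subseteq U_a$, with one Boolean variable for each element of each universe. The function
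\[
  \mathrm{SUM}_{U_1,\dots,U_k}(X_1,\dots,X_k)
  =\bigvee_{\substack{u_a\in U_a\\ u_1+\dots+u_k=0}}\ \bigwedge_{a=1}^k\,[u_a\in X_a]
\]
is a monotone $k$-DNF, and meet-in-the-middle is a monotone circuit for it. For $k=3$ this setting is known as 3SUM in a preprocessed universe. Algorithms that may subtract answer such queries in subquadratic time~\cite{CL15}, and even in time $\widetilde O(n^{3/2})$~\cite{KPS25}. When the universes are intervals, fast multiplication gives non-monotone circuits of nearly linear size. The question we address is: \emph{can a monotone circuit beat meet-in-the-middle by a polynomial factor?}

Existing lower bounds leave room for this. Triangle detection is a special case of 3SUM in a fixed universe. So the bounds of Razborov~\cite{Razborov85} and of Alon and Boppana~\cite{AB87} give $n^{3/2}/\mathrm{polylog}(n)$ for some universes of size $n$. To our knowledge, no larger exponent was known for any explicit monotone 3-DNF. For large fixed $k$, Andreev's polynomial function and its relatives give explicit $k$-DNFs of complexity $n^{\Omega(k)}$~\cite{Andreev85,AB87,HR00,CKR22}, but we know of no such bound with exponent $k/2$.

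More is known about Boolean convolution, where the circuit outputs the whole sumset $X_1+X_2$. After work of Weiss~\cite{Weiss83} and Blum~\cite{Blum85}, Grinchuk and Sergeev~\cite{GS11} proved a nearly quadratic monotone lower bound. These arguments use the fact that there are many outputs. A circuit for 3SUM produces a single bit, and it need not compute the sumset on the way.

\subsection{Our Results}

We show that the answer to the question is no. Write $\Cand(f)$ for the least number of fan-in-two AND gates in a monotone circuit for $f$. The OR gates are not counted.

For 3SUM, the result holds in every universe: up to a subpolynomial factor, a monotone circuit has to spend one gate on each solution.

\begin{theorem}\label{thm:3sum}
There is an absolute constant $c$ with the following property. Let $U_1,U_2,U_3$ be nonempty finite sets of integers, let $N=|U_1|+|U_2|+|U_3|$, and let $P$ be the number of zero-sum triples in $U_1\times U_2\times U_3$. Then
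\[
  P\cdot 2^{-c\sqrt{\log N}}\ \le\ \Cand(\mathrm{SUM}_{U_1,U_2,U_3})\ \le\ 2P .
\]
In particular, the universes $U_1=U_2=\{1,\dots,n\}$ and $U_3=\{-2n,\dots,-1\}$ require $n^2\cdot 2^{-O(\sqrt{\log n})}$ AND gates.
\end{theorem}

For larger $k$ we determine the worst-case exponent.

\begin{theorem}\label{thm:ksum}
Fix $k\ge3$. For all universes of size at most $n$, the function $\mathrm{SUM}_{U_1,\dots,U_k}$ has a monotone circuit with $O(n^{\lceil k/2\rceil})$ gates. For every $n\ge 3$ there are explicit arithmetic progressions $U_1,\dots,U_k$, each of size at most $n$, such that
\[
  \Cand(\mathrm{SUM}_{U_1,\dots,U_k})\ \ge\ n^{\lceil k/2\rceil}\cdot 2^{-O(\sqrt{\log n})}.
\]
\end{theorem}

Both theorems come from a general criterion, Theorem~\ref{thm:criterion}. It says that a distribution of negative inputs needs only \emph{pairwise} independence to give a lower bound. Table~\ref{tab:results} lists further consequences.

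\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|}
\hline
problem & exponent & proved in\\
\hline
3SUM on an interval of length $n$ & $2$ & Theorem~\ref{thm:3sum}\\
$k$-SUM, worst universes of size $n$ & $\lceil k/2\rceil$ & Theorem~\ref{thm:ksum}\\
$m$ equations in general position, $k$ unknowns in $[-n,n]$ & $\min\{m+1,\,k-m\}$ & Theorem~\ref{thm:systems}\\
collinear triple in a subset of an explicit set of $O(n)$ points & $2$ & Corollary~\ref{cor:collinear}\\
three-term progression in a subset of $\{1,\dots,n\}$ & $2$ & Corollary~\ref{cor:ap}\\
\hline
\end{tabular}
\caption{An entry $e$ means that $O(n^e)$ monotone gates suffice and that $n^e\cdot2^{-O(\sqrt{\log n})}$ AND gates are necessary. The parameters $k\ge 3$ and $1\le m\le k-2$ are fixed.}
\label{tab:results}
\end{table}

\paragraph{What is not proved.} The exponents above are exact, but we do not know whether the factor $2^{O(\sqrt{\log n})}$ can be removed. We also do not obtain explicit $k$-DNFs of complexity close to the trivial bound $n^k$. The third row of the table shows that the linear systems we consider cannot exceed the exponent $\lceil k/2\rceil$.

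\section{Technical Overview}

We describe the argument for 3SUM on an interval, where there are $n^2$ solutions.

\subsection{Overview of Previous Work}

\paragraph{The method of approximations.} The simplest form of Razborov's method~\cite{Razborov85} replaces every gate by an OR of at most $K$ variables, or by the constant $1$. A modern account is in~\cite[Chapter~9]{Jukna12}. At an AND gate one keeps only the variables common to the two sides. This can wrongly reject a solution only if the solution contains one variable from each side. Two variables lie in at most one solution, so each AND gate loses at most $K^2$ solutions.

At an OR gate one takes the union, and if it has more than $K$ variables one rounds it up to $1$. This can wrongly accept a negative input. To control the damage we need a random solution-free set $S$ that meets every fixed set of $K$ variables, except with probability much smaller than the inverse of the circuit size. Given such an $S$, the method yields a lower bound of $n^2/K^2$.

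\paragraph{Independent negative inputs.} The usual choice of $S$ is built from many independent coin flips: a random coloring in~\cite{Razborov85,AB87}, or a random subset in~\cite{Andreev85,HR00,Rossman14,CKR22}. A random subset of an interval is likely to be solution-free only at density $O(n^{-2/3})$. This forces $K$ to be at least about $n^{2/3}$, and the resulting bound is less than linear.

There is no such difficulty for convolution, where the outputs can be tested one at a time. To avoid one sum $\sigma$, choose $X_1$ by fair coin flips and let $X_2$ be the complement of $\sigma-X_1$. Then $K=O(\log n)$ is enough. With a single output, a dense set has to avoid $n^2$ solutions simultaneously, and independent coin flips cannot achieve that.

\paragraph{Linear hashing.} Dense solution-free sets do exist. Erd\H{o}s~\cite{Erdos65} found them by multiplying by a random real number and keeping the elements that land in a sum-free arc modulo $1$. We add random offsets that cancel on every solution, as in the hashing step of Coppersmith and Winograd~\cite{CW90}. Choose $\theta$ and $\phi_1,\phi_2,\phi_3$ uniformly modulo $1$, subject to $\phi_1+\phi_2+\phi_3=0$, and keep $u\in U_a$ when
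\[
  \theta u+\phi_a\in(0,1/3)\pmod 1 .
\]
The set we keep is solution-free and has expected density $1/3$. Within one universe, the elements are kept pairwise independently.

\subsection{Our Improvements}

\paragraph{Why one hash function is not enough.} By pairwise independence, a set of $K$ variables is missed with probability $O(1/K)$. This is the truth when the set is an arithmetic progression. With probability $\Omega(1/K)$ the entire progression is mapped into an arc of length $1/10$, and such an arc often avoids $(0,1/3)$. A union bound over $t$ gates would therefore need $K\ge t$, which is useless.

The obvious ways of repeating the experiment do not help. The union of several solution-free sets usually contains a solution. Their intersection is solution-free, but it misses even more sets.

\paragraph{An almost unanimous vote.} We draw $3s$ hashed sets independently and keep an element if it is absent from fewer than $s$ of them. The result is still solution-free. Indeed, the three elements of a solution would together be absent fewer than $3s$ times, so one of the hashed sets would contain all three. Closure under such votes is familiar from the theory of near-unanimity operations~\cite{BP75}. What we use is that the vote also amplifies the hitting probability.

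Fix $K$ variables from one universe, and reveal the hashed sets one by one. In each round, retain those variables that belong to the new set. If too few of them do, skip the round. The pool shrinks by a constant factor per round, so for a suitable $K=2^{O(s)}$ it always has at least $2^{s+O(1)}$ members. A round is then skipped with probability at most $2^{-s}$, by Chebyshev's inequality. The vote forgives up to $s-1$ skipped rounds, and $s$ skips have probability about $2^{-s^2}$.

Thus we pay $2^{O(s)}$ in the size of the sets and gain $2^{-s^2}$ in the error. Taking $s=\Theta(\sqrt{\log n})$ makes the error polynomially small while $K$ stays subpolynomial.

\paragraph{From 3SUM to $k$-SUM.} For larger $k$, the approximators are DNFs whose terms have fewer than $\lceil k/2\rceil$ variables. We choose universes in which the single equation encodes $m=\lfloor k/2\rfloor$ linear equations in general position. Two things then hold. Any $\lceil k/2\rceil$ variables lie in at most one solution, which controls the AND gates. Any $m$ universes receive mutually independent hash functions, which lets us apply the vote to the petals of a sunflower. These requirements pull $m$ in opposite directions, and they balance at the meet-in-the-middle exponent.

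\section{Preliminaries}

Logarithms are to base $2$, and $[k]=\{1,\dots,k\}$.

\subsection{Monotone Circuits}

A \emph{monotone circuit} is built from variables, the constants $0$ and $1$, and AND and OR gates of fan-in two. We identify an input with the set of variables that it sets to $1$. Setting some variables to $0$ does not increase $\Cand$.

Suppose a circuit has AND gates $g_1,\dots,g_t$, listed in topological order. By expanding the OR gates we can write
\begin{equation}\label{eq:normal}
  g_i=o_{2i-1}\wedge o_{2i}\quad(1\le i\le t),\qquad \text{output}=o_{2t+1}.
\end{equation}
Here each $o_j$ is a possibly empty OR of variables, the constant $1$, and earlier AND gates.

\subsection{Terms and Solutions}

Let the variable set be $V=V_1\sqcup\dots\sqcup V_k$, where $k\ge 3$ and each part is nonempty, and put $N=|V|$. A \emph{term} is a subset $T\subseteq V$ with at most one variable in each part. Its \emph{support} is $\supp T=\{a\in[k]:T\cap V_a\ne\emptyset\}$. A family $\calA$ of terms \emph{accepts} a set $X\subseteq V$ if some member of $\calA$ is contained in $X$.

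Let $\calP$ be a family of terms of size $k$, called \emph{solutions}. We write $f_\calP$ for the monotone function that equals $1$ on exactly the sets accepted by $\calP$. A set is \emph{solution-free} if $\calP$ does not accept it.

\subsection{Sunflowers}

Distinct sets $T_1,\dots,T_K$, with $K\ge2$, form a \emph{sunflower} with \emph{core} $C$ if $T_i\cap T_j=C$ whenever $i\neq j$. The sets $T_i\setminus C$ are its \emph{petals}.

\begin{theorem}[Erd\H{o}s and Rado~\cite{ER60}]\label{thm:sunflower}
For $j\ge1$ and $K\ge 2$, every family of more than $j!\,(K-1)^j$ sets of size $j$ contains a sunflower with $K$ members.
\end{theorem}

\subsection{Linear Forms on the Torus}

Let $\T=\R/\Z$. We use the following standard fact.

\begin{lemma}\label{lem:torus}
Let $L_1,\dots,L_j$ be linear forms in $b$ unknowns, with integer coefficients, that are linearly independent over $\Q$. If $\xi$ is uniform on $\T^b$, then $(L_1(\xi),\dots,L_j(\xi))$ is uniform on $\T^j$.
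\end{lemma}

\begin{proof}
For every nonzero $w\in\Z^j$, the form $\sum_i w_iL_i$ is nonzero and has integer coefficients. Hence $\exp(2\pi\sqrt{-1}\sum_i w_iL_i(\xi))$ has mean zero. So all nontrivial Fourier coefficients of the distribution vanish.
\end{proof}

\section{Proof Outline}

The following definition is all that the circuit lower bound needs to know about the problem.

\begin{definition}[Pairwise independent test]\label{def:test}
Let $1\le r<k$ and $0<p<1$. An \emph{$(r,p)$-test} for $\calP$ is a random set $R\subseteq V$ with the following properties.
\begin{enumerate}
\item $R$ is always solution-free.
\item $\Pr[T\subseteq R]=p^{|T|}$ for every term $T$ with $|T|\le r$.
\item $\Pr[T\cup T'\subseteq R]=p^{2|T|}$ for all disjoint terms $T,T'$ with $\supp T=\supp T'$ and $|T|\le r$.
\end{enumerate}
\end{definition}

\begin{theorem}[Lower bound criterion]\label{thm:criterion}
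For all $k\ge 3$ and $0<p<1$ there is a constant $c=c(k,p)$ such that the following holds. Suppose that $\calP$ has an $(r,p)$-test, and that every set of $r+1$ variables is contained in at most $\Delta$ solutions, where $\Delta\ge1$. Then
\[
  \Cand(f_\calP)\ \ge\ \frac{|\calP|}{\Delta}\cdot 2^{-c\sqrt{\log N}} .
\]
\end{theorem}

The rest of the paper has four steps.
\begin{enumerate}
\item \textbf{Hashing} (Section~\ref{sec:hash}). A system of $m$ equations in general position has an $(r,1/k)$-test for every $r\le m$.
\item \textbf{Voting} (Section~\ref{sec:vote}). From any test we build a random solution-free set that almost always contains one of $K$ given disjoint terms.
\item \textbf{Approximating the circuit} (Section~\ref{sec:approx}). Using this set as the negative input, we prove Theorem~\ref{thm:criterion}.
\item \textbf{Counting solutions} (Section~\ref{sec:apps}). We evaluate $|\calP|/\Delta$ for each problem in Table~\ref{tab:results}.
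\end{enumerate}

\section{Hashing Stage}\label{sec:hash}

Let $1\le m<k$. We say that $h_1,\dots,h_k\in\Z^m$ are \emph{in general position} if any $m$ of them are linearly independent over $\Q$. Given nonempty finite sets $U_1,\dots,U_k\subseteq\Z$, let $V_a=\{a\}\times U_a$. Let $\calP$ consist of the terms $\{(1,x_1),\dots,(k,x_k)\}$ with
\begin{equation}\label{eq:system}
  x_1h_1+\dots+x_kh_k=0 .
\end{equation}

\begin{prop}\label{prop:hash}
If $h_1,\dots,h_k$ are in general position and $1\le r\le m$, then $\calP$ has an $(r,1/k)$-test.
\end{prop}

Combining this with Theorem~\ref{thm:criterion} gives the form in which we apply our results.

\begin{cor}\label{cor:linear}
Suppose $h_1,\dots,h_k$ are in general position and $1\le r\le m$. If every $r+1$ variables lie in at most $\Delta$ solutions, where $\Delta\ge1$, then $\Cand(f_\calP)\ge(|\calP|/\Delta)\cdot2^{-c\sqrt{\log N}}$. The constant $c$ depends only on $k$.
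\end{cor}

\begin{proof}[Proof of Proposition~\ref{prop:hash}]
Choose $\theta\in\T^m$ and $\phi_1,\dots,\phi_{k-1}\in\T$ uniformly and independently, and set $\phi_k=-(\phi_1+\dots+\phi_{k-1})$. To the variable $(a,x)$ assign the form
\[
  L_{a,x}=x\,\langle h_a,\theta\rangle+\phi_a .
\]
This is an integer linear form in the coordinates of $\theta$ and in $\phi_1,\dots,\phi_{k-1}$. Let $I\subseteq\T$ be the image of the open interval $(0,1/k)$, and define
\[
  R=\{(a,x)\in V: L_{a,x}\in I\}.
\]

If $x_1,\dots,x_k$ satisfy \eqref{eq:system}, then $\sum_aL_{a,x_a}=0$ in $\T$. On the other hand, a sum of $k$ numbers from $(0,1/k)$ lies in $(0,1)$, so it is nonzero in $\T$. Hence $R$ contains no solution.

Now fix $J\subseteq[k]$ with $|J|\le r$. Since $|J|\le k-1$, the forms $\phi_a$ with $a\in J$ are linearly independent. So for any term $\{(a,x_a):a\in J\}$, the forms $L_{a,x_a}$ are linearly independent. Lemma~\ref{lem:torus} gives the second property of a test.

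For the third property, take two disjoint terms $\{(a,x_a):a\in J\}$ and $\{(a,y_a):a\in J\}$. Disjointness means that $x_a\ne y_a$ for all $a\in J$. Suppose that
\[
  \sum_{a\in J}\bigl(\alpha_aL_{a,x_a}+\beta_aL_{a,y_a}\bigr)=0
\]
as a linear form, with rational coefficients $\alpha_a,\beta_a$. The part involving the $\phi$'s gives $\beta_a=-\alpha_a$. The part involving $\theta$ then gives $\sum_{a\in J}\alpha_a(x_a-y_a)h_a=0$. As $|J|\le m$, general position implies that every $\alpha_a$ is zero. Thus the $2|J|$ forms are linearly independent, and by Lemma~\ref{lem:torus} they all lie in $I$ with probability $k^{-2|J|}$.
\end{proof}

\section{Voting Stage}\label{sec:vote}

Fix an $(r,p)$-test $R$ for $\calP$ and an integer $s\ge1$. Put
\begin{equation}\label{eq:K}
  \rho=p^r,\qquad K=\ceil{\frac{2^{k+s+2}}{\rho}\Bigl(\frac{2}{\rho}\Bigr)^{ks}} .
\end{equation}
Let $R_1,\dots,R_{ks}$ be independent copies of $R$, and define
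\[
  S=\bigl\{v\in V:\ v\notin R_\ell\text{ for at most } s-1\text{ indices }\ell\in[ks]\bigr\}.
\]

\begin{prop}\label{prop:vote}
The random set $S$ has the following properties.
\begin{enumerate}
\item[(a)] $S$ is always solution-free.
\item[(b)] $\Pr[T\subseteq S]\ge\rho^{ks}$ for every term $T$ with $|T|\le r$.
\item[(c)] Let $T_1,\dots,T_K$ be pairwise disjoint terms with the same support $J$, where $1\le|J|\le r$. Then
\[
  \Pr[\,T_i\not\subseteq S\text{ for all }i\in[K]\,]\le2^{-s^2}.
\]
\end{enumerate}
\end{prop}

The rest of this section proves the proposition.

\subsection{Avoiding Solutions}

Suppose that $S$ contains a solution $Q$. Each of the $k$ variables of $Q$ is absent from at most $s-1$ of the sets $R_\ell$. So at most $k(s-1)<ks$ of these sets fail to contain $Q$. Some $R_\ell$ therefore contains $Q$, contrary to the definition of a test. This proves (a).

A term that is contained in every $R_\ell$ is contained in $S$. This happens with probability $p^{|T|ks}\ge\rho^{ks}$, which proves (b).

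\subsection{Hitting Disjoint Terms}

Let $T_1,\dots,T_K$ be as in (c). We define families $\calF_0\supseteq\calF_1\supseteq\dots\supseteq\calF_{ks}$, starting from $\calF_0=\{T_1,\dots,T_K\}$. In round $\ell$, let
\[
  \calG_\ell=\{T\in\calF_{\ell-1}:T\subseteq R_\ell\}.
\]
If $|\calG_\ell|\ge(\rho/2)|\calF_{\ell-1}|$, set $\calF_\ell=\calG_\ell$. Otherwise we say that round $\ell$ is \emph{skipped}, and set $\calF_\ell=\calF_{\ell-1}$. In both cases $|\calF_\ell|\ge(\rho/2)|\calF_{\ell-1}|$. By \eqref{eq:K}, for every outcome and every $\ell\le ks$,
\begin{equation}\label{eq:pool}
  |\calF_\ell|\ \ge\ K(\rho/2)^{ks}\ \ge\ 2^{k+s+2}/\rho .
\end{equation}

\begin{claim}\label{cl:skip}
Conditioned on any values of $R_1,\dots,R_{\ell-1}$, round $\ell$ is skipped with probability at most $2^{-k-s}$.
\end{claim}

\begin{proof}
The conditioning fixes $\calF_{\ell-1}$ and does not affect $R_\ell$. By Definition~\ref{def:test}, $|\calG_\ell|$ is a sum of $|\calF_{\ell-1}|$ pairwise independent indicators, each of mean $p^{|J|}\ge\rho$. Let $\mu$ be its mean. Its variance is at most $\mu$, and $\mu\ge\rho|\calF_{\ell-1}|\ge2^{k+s+2}$ by \eqref{eq:pool}. If the round is skipped, then $|\calG_\ell|<\mu/2$. By Chebyshev's inequality this has probability at most $4/\mu\le2^{-k-s}$.
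\end{proof}

By Claim~\ref{cl:skip}, any $s$ specified rounds are all skipped with probability at most $2^{-(k+s)s}$. Hence
\[
  \Pr[\text{at least $s$ rounds are skipped}]\ \le\ \binom{ks}{s}2^{-(k+s)s}\ \le\ 2^{-s^2}.
\]
Suppose that at most $s-1$ rounds are skipped. By \eqref{eq:pool} we can pick $T\in\calF_{ks}$. This term is contained in $R_\ell$ for every round $\ell$ that was not skipped. So each of its variables is absent from at most $s-1$ of the sets, which means that $T\subseteq S$. This proves (c). \qed

\section{Approximating the Circuit}\label{sec:approx}

In this section we prove Theorem~\ref{thm:criterion}. Given Proposition~\ref{prop:vote}, the argument follows the sunflower scheme of Razborov~\cite{Razborov85} and Alon and Boppana~\cite{AB87}. We may assume that $\calP$ is nonempty. With $\rho=p^r$, set
\begin{equation}\label{eq:s}
  s=1+\ceil{k\log(1/\rho)+\sqrt{(2k+1)\log(N+1)}} .
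\end{equation}
Let $K$ and $S$ be as in Section~\ref{sec:vote}, and put $M=2^k\,r!\,K^r$. For fixed $k$ and $p$ we have $s=O(\sqrt{\log N})$, and hence $M=2^{O(\sqrt{\log N})}$. It therefore suffices to prove the following.

\begin{prop}\label{prop:count}
Every monotone circuit for $f_\calP$ has at least $|\calP|/(\Delta M^2)$ AND gates.
\end{prop}

Call a term \emph{short} if it has at most $r$ variables. The empty term is short, and there are at most $(N+1)^r$ short terms. We approximate each part of the circuit by a family of short terms.

\subsection{Plucking}

Let $\calA$ be a family of short terms. As long as $\calA$ contains $K$ terms that have the same support and form a sunflower, delete them and insert the core. If there are several choices, use a fixed rule. Each step makes the family smaller, so the process stops after at most $(N+1)^r$ steps. Call the result $\calA^*$.

\begin{claim}\label{cl:pluck}
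The family $\calA^*$ has at most $M$ terms and accepts every set that $\calA$ accepts. Moreover,
\[
  \Pr[\calA^*\text{ accepts }S\text{ and }\calA\text{ does not}]\le(N+1)^r\,2^{-s^2}.
\]
\end{claim}

\begin{proof}
There are at most $2^k$ supports. By Theorem~\ref{thm:sunflower}, $\calA^*$ has at most $r!\,K^r$ terms with any one nonempty support, and it has at most one term with empty support. This bounds $|\calA^*|$. A step replaces some terms by a common subset of them, so no accepted set becomes rejected.

Consider one step, with sunflower $T_1,\dots,T_K$ and core $C$. The petals $T_i\setminus C$ are pairwise disjoint terms with the common support $\supp T_1\setminus\supp C$. This support is nonempty, because the $T_i$ are distinct and have the same size. If $S$ is accepted after the step but not before it, then $S$ contains $C$ and none of the $T_i$. So $S$ contains no petal. By Proposition~\ref{prop:vote}(c), this has probability at most $2^{-s^2}$. A union bound over the steps finishes the proof.
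\end{proof}

\subsection{Approximating an AND Gate}

For families $\calA$ and $\calB$ of short terms, let
\[
  \calA\sqcap\calB=\{A\cup B:\ A\in\calA,\ B\in\calB,\ A\cup B\text{ is a short term}\}.
\]

\begin{claim}\label{cl:and}
Every set accepted by $\calA\sqcap\calB$ is accepted by both $\calA$ and $\calB$. At most $\Delta|\calA||\calB|$ solutions are accepted by both $\calA$ and $\calB$ but not by $\calA\sqcap\calB$.
\end{claim}

\begin{proof}
The first statement is immediate. For the second, let $Q$ be such a solution, and take $A\in\calA$ and $B\in\calB$ contained in $Q$. The union $A\cup B$ is a term, since it is a subset of $Q$. It is not short, since otherwise $\calA\sqcap\calB$ would accept $Q$. So it has at least $r+1$ variables, and at most $\Delta$ solutions contain it. Now sum over the pairs $(A,B)$.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
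Suppose that a circuit of the form \eqref{eq:normal} computes $f_\calP$ with $t<|\calP|/(\Delta M^2)$ AND gates. We assign a family of short terms to each of its parts, in topological order.
\begin{itemize}
\item A variable $v$ gets $\{\{v\}\}$, and the constant $1$ gets $\{\emptyset\}$.
\item An OR $o_j$ gets $\calA_j^*$, where $\calA_j$ is the union of the families of its inputs.
\item An AND gate $g_i$ gets $\calA_{2i-1}^*\sqcap\calA_{2i}^*$.
\end{itemize}
These families depend only on the circuit and the parameters, and not on $S$.

Say that a solution is \emph{lost} at $g_i$ if it is accepted by $\calA^*_{2i-1}$ and $\calA^*_{2i}$ but not by the family of $g_i$. By Claims~\ref{cl:pluck} and~\ref{cl:and}, at most $t\Delta M^2<|\calP|$ solutions are lost in total. Take a solution $Q$ that is lost nowhere. By induction along the circuit, every part that evaluates to $1$ on $Q$ has a family that accepts $Q$. In particular $\calA^*_{2t+1}$ accepts $Q$, so it contains at least one short term. Proposition~\ref{prop:vote}(b) gives
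\begin{equation}\label{eq:lower}
  \Pr[\calA^*_{2t+1}\text{ accepts }S]\ \ge\ \rho^{ks}.
\end{equation}

Say that $S$ is \emph{bad} if, for some $j$, it is accepted by $\calA_j^*$ but not by $\calA_j$. Suppose $S$ is not bad. By induction and the first part of Claim~\ref{cl:and}, every part whose family accepts $S$ evaluates to $1$ on $S$. The output evaluates to $0$ on $S$, by Proposition~\ref{prop:vote}(a). Thus $\calA^*_{2t+1}$ accepts $S$ only when $S$ is bad. Since $t<|\calP|\le N^k$ and $r<k$, Claim~\ref{cl:pluck} gives
\begin{equation}\label{eq:upper}
  \Pr[\calA^*_{2t+1}\text{ accepts }S]\ \le\ (2t+1)(N+1)^r\,2^{-s^2}\ \le\ (N+1)^{2k+1}\,2^{-s^2}.
\end{equation}

Comparing \eqref{eq:lower} with \eqref{eq:upper} and taking logarithms, we obtain
\[
  s\bigl(s-k\log(1/\rho)\bigr)\ \le\ (2k+1)\log(N+1).
\]
By \eqref{eq:s}, both factors on the left are larger than $\sqrt{(2k+1)\log(N+1)}$. This is a contradiction.
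\end{proof}

\section{Applications}\label{sec:apps}

\paragraph{3SUM.} We start with a single equation in three unknowns.

\begin{proof}[Proof of Theorem~\ref{thm:3sum}]
The defining DNF has $2P$ AND gates. For the lower bound, apply Corollary~\ref{cor:linear} with $k=3$, $m=r=1$ and $h_1=h_2=h_3=1$. Two variables lie in at most one solution, so we may take $\Delta=1$. The universes in the last sentence of the theorem have $P=n^2$ and $N=4n$.
\end{proof}

\paragraph{Systems of equations.} For a system there are two natural circuits: list all solutions, or keep track of all partial sums. The better of the two has the optimal exponent.

\begin{theorem}\label{thm:systems}
Fix $1\le m\le k-2$ and vectors $h_1,\dots,h_k\in\Z^m$ in general position. Let $\calP$ be the family of solutions of \eqref{eq:system} with $U_a=\{-n,\dots,n\}$ for all $a$, and let $e=\min\{m+1,\,k-m\}$. Then $f_\calP$ has a monotone circuit with $O(n^e)$ gates, and
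\[
  \Cand(f_\calP)\ge n^e\cdot2^{-O(\sqrt{\log n})}.
\]
\end{theorem}

\begin{proof}
By general position, any $k-m$ of the unknowns determine the other $m$. So $|\calP|=O(n^{k-m})$, and the DNF has $O(n^{k-m})$ gates. For the other upper bound, note that for each $j$ the partial sum $x_1h_1+\dots+x_jh_j$ takes $O(n^m)$ values. Use one gate for each $j$ and each value, saying whether the input allows that value. Such a gate is an OR of $O(n)$ ANDs, each combining a gate for $j-1$ with a variable. The total is $O(n^{m+1})$.

For the lower bound we first count solutions. The $(n+1)^k$ tuples in $\{0,\dots,n\}^k$ give only $O(n^m)$ values of $\sum_a x_ah_a$. So some $\Omega(n^{k-m})$ tuples give the same value. Subtracting one of them from all of them shows that $|\calP|=\Omega(n^{k-m})$.

Take $r=e-1$, so that $1\le r\le m$. After fixing $e$ unknowns, any further $k-m-e$ unknowns determine the solution. Hence we may take $\Delta=(2n+1)^{k-m-e}$. Then $|\calP|/\Delta=\Omega(n^e)$ and $N=k(2n+1)$, and Corollary~\ref{cor:linear} applies.
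\end{proof}

\paragraph{$k$-SUM.} We encode $\lfloor k/2\rfloor$ equations as the digits of a single equation.

\begin{proof}[Proof of Theorem~\ref{thm:ksum}]
Let $m=\lfloor k/2\rfloor$, so that $k-m=\lceil k/2\rceil$ and $1\le m\le k-2$.

For the upper bound, the sums of elements from $j$ given universes take at most $n^j$ values. Adding one universe at a time, we can compute with $O(n^j)$ gates which of these values the input attains. Do this for the first $k-m$ universes and for the last $m$. Then take the OR, over all values $\sigma$ that can occur on the left, of ``$\sigma$ is attained on the left and $-\sigma$ on the right''. This uses $O(n^{k-m})$ gates.

For the lower bound, let $h_a=(1,a,a^2,\dots,a^{m-1})$. These vectors are in general position by the Vandermonde determinant. Put $n'=\lfloor(n-1)/2\rfloor$ and $B=n'k^m+1$, and define
\[
  c_a=\sum_{j=0}^{m-1}a^jB^j,\qquad U_a=\{x\,c_a:\ x\in\Z,\ |x|\le n'\}.
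\]
For integers $|x_a|\le n'$ we have
\[
  \sum_{a=1}^k x_ac_a=\sum_{j=0}^{m-1}\sigma_jB^j,\qquad\text{where }\sigma_j=\sum_{a=1}^k x_aa^j\text{ and }|\sigma_j|<B .
\]
This vanishes only if every $\sigma_j$ vanishes, since otherwise the first nonzero $\sigma_j$ would be divisible by $B$. So, up to renaming variables, $\mathrm{SUM}_{U_1,\dots,U_k}$ is the function of Theorem~\ref{thm:systems} with parameter $n'$. Its exponent is $\min\{m+1,k-m\}=\lceil k/2\rceil$.
\end{proof}

\paragraph{Collinear triples.} The next two problems have a single input set. In both, we restrict to a universe on which the problem splits into three parts. Both have $O(n^2)$ minterms of size three, which gives the upper bounds in Table~\ref{tab:results}.

\begin{cor}\label{cor:collinear}
There is an explicit set of $4n$ points in the plane such that deciding whether a given subset contains three collinear points requires $n^2\cdot2^{-O(\sqrt{\log n})}$ AND gates in a monotone circuit.
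\end{cor}

\begin{proof}
Let
\[
  U_1=\{10n+1,\dots,11n\},\quad U_2=\{20n+1,\dots,21n\},\quad U_3=\{-32n,\dots,-30n-1\}.
\]
Take the points $(u,u^3)$ for $u\in U_1\cup U_2\cup U_3$. Three distinct points of this curve are collinear exactly when their first coordinates sum to zero (compare~\cite{GO95}). A zero-sum triple from these ranges has two positive members, whose sum lies in $(30n,32n]$. Two members of $U_1$ sum to at most $22n$, and two members of $U_2$ sum to more than $40n$. So the triple has one member in each $U_a$. The function is therefore $\mathrm{SUM}_{U_1,U_2,U_3}$, which has $n^2$ solutions. Apply Theorem~\ref{thm:3sum}.
\end{proof}

\paragraph{Arithmetic progressions.} Here we use the fact that Corollary~\ref{cor:linear} holds for arbitrary universes. We also use Behrend's theorem~\cite{Behrend46}: the set $[b]$ has a subset of size $b\cdot2^{-O(\sqrt{\log b})}$ with no nontrivial three-term progression.

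\begin{cor}\label{cor:ap}
Deciding whether a subset of $[n]$ contains a nontrivial three-term arithmetic progression requires $n^2\cdot2^{-O(\sqrt{\log n})}$ AND gates in a monotone circuit.
\end{cor}

\begin{proof}
Let $n$ be large, let $b=\lfloor n/23\rfloor$, and let $D\subseteq[b]$ be Behrend's set. For $d_1,d_2,d_3\in D$, the number $d_1-2d_2+d_3$ has absolute value less than $2b$. So some value $\tau$ with $|\tau|<2b$ is taken by at least $|D|^3/(4b)$ triples. Define
\[
  U_1=D,\qquad U_2=D+10b,\qquad U_3=D+20b-\tau .
\]
These are subsets of $[n]$, in increasing order. Each has diameter less than $b$, and any two are at distance more than $7b$. Set all variables outside their union to $0$.

Consider an increasing three-term progression in the union. If two consecutive terms lie in the same $U_a$, then the common difference is less than $b$. All three terms then lie in $U_a$, which is impossible. So the progression is a solution of $x_1-2x_2+x_3=0$ with $x_a\in U_a$. Conversely, every such solution is a nontrivial progression.

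There are at least $|D|^3/(4b)=n^2\cdot2^{-O(\sqrt{\log n})}$ solutions, and two variables lie in at most one of them. Apply Corollary~\ref{cor:linear} with $m=r=\Delta=1$ and $(h_1,h_2,h_3)=(1,-2,1)$.
\end{proof}

\end{document}
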